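\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\td}{td}
\def\F{\mathbb{F}}
\def\sA{\mathcal{A}}
\def\sI{\mathcal{I}}
\def\sJ{\mathcal{J}}
\def\bx{\mathbf{x}}

\begin{document}
\title{Rank Completion Along a Matrix Product: Polynomial-Size Hitting Sets for Branching Programs of Bounded Width and Read}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Oblivious algebraic branching programs are a basic test case for the derandomization of polynomial identity testing. This work shows that, for all constants $k$ and $w$, the programs of width $w$ that read each variable at most $k$ times have an explicit hitting set of polynomial size. The construction works in every characteristic and does not depend on the order in which the variables are read. The previous general bound for $k\ge2$ was $2^{\widetilde O(n^{1-1/2^{k-1}})}$ and required knowledge of that order. The case $k=1$ removes both the known-order and the characteristic restrictions from the constant-width theorem of Gurjar, Korwar, and Saxena. More generally, a Shpilka--Volkovich generator with $(4kw)^{O(k^2)}$ seed variables is shown to create no new algebraic relation among the entries of the matrix product. The proof uses a rank-completion step resembling the one behind Vandermeulen's silhouette operator.
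\end{abstract}

\section{Introduction}
Deciding whether an algebraic computation produces the zero polynomial is easy with randomness, and doing so deterministically is a central problem of complexity theory. The black-box version asks for a \emph{hitting set}: an explicit list of points such that every nonzero polynomial in a given class is nonzero at one of them. Much of the work on this problem concerns \emph{oblivious algebraic branching programs}, the algebraic counterpart of small-memory computation. Such a program computes
\begin{equation}\label{eqn:model}
f(x_1,\ldots,x_n)=u^\top A_1(x_{\sigma(1)})\,A_2(x_{\sigma(2)})\cdots A_N(x_{\sigma(N)})\,v,
\end{equation}
where each $A_\nu$ is a $w\times w$ matrix of univariate polynomials and $u,v$ are constant vectors. Its \emph{width} is $w$, and it is \emph{read-$k$} if $\sigma$ takes each value at most $k$ times.

Constant width has proved difficult even for $k=1$. Gurjar, Korwar, and Saxena \cite{gks} obtained polynomial-size hitting sets in that case when $\sigma$ is known and the characteristic is zero or large, and they asked whether these two restrictions can be removed. For unknown $\sigma$, the best published size is $n^{O(\log n/\log\log n)}$ \cite{gg}. For $k\ge2$, the test of Anderson, Forbes, Saptharishi, Shpilka, and Volk \cite{afssv} takes time $2^{\widetilde O(n^{1-1/2^{k-1}})}$ and needs $\sigma$. No polynomial-time test appears to have been known for read-twice programs of constant width, even when the entire program is given.

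This work settles the constant-width problem for every constant $k$. Theorem~\ref{thm:main} and Corollary~\ref{cor:hitting} give a hitting set of polynomial size that serves all orders $\sigma$ at once, in every characteristic. For fixed $k$ the exponent is polynomial in $w$. The size is therefore quasipolynomial at polylogarithmic width and $2^{n^{o(1)}}$ at width $n^{o(1)}$. No improvement is claimed for arbitrary polynomial width.

One step of the argument resembles the proof in \cite{silhouette} that a low-rank measure on the plane is determined by finitely many projections. There, a submatrix that already attains the full rank forces one missing corner, and repeating this step carries information from a few directions to infinitely many. The same configuration occurs inside a matrix product. For consecutive subproducts $X,Y,Z$, the block matrix
\begin{equation}\label{eqn:corner}
\begin{bmatrix}XYZ&\boxed{XY}\\ YZ&Y\end{bmatrix}
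\end{equation}
has the rank of $Y$. If $YZ$ attains this rank, the boxed block is forced by the other three. This step is used here in two ways. It transfers rank information from short windows to arbitrarily long products. It also shows that a stretch of constant rank loses no information about the earlier state. Since the state has only $w^2$ entries, few variables in such a stretch can be indispensable. Induction on the rank then takes $w$ rounds, in place of the $\log n$ rounds of induction on the length.

Section~\ref{sec:sharp} shows that the main theorem fails if either the width or the number of reads is unrestricted.

\section{Main Theorems}\label{sec:main}
This section states the central result and the hitting set that follows from it. Both are proved in Section~\ref{sec:proof}.

\subsection{Notation and Definitions}
Write $[n]=\{1,\ldots,n\}$, and let $x_S$ denote the variables indexed by $S\subseteq[n]$. The field $\F$ is arbitrary. As usual for hitting sets, a field that is too small is replaced by an extension. The matrices $A_\nu$ in \eqref{eqn:model} are the \emph{layers} of the program, and layer $\nu$ \emph{reads} $x_{\sigma(\nu)}$. Put $A=A_1\cdots A_N$, and let $\F[A]\subseteq\F[x_1,\ldots,x_n]$ be the algebra generated by the entries of $A$.

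Fix distinct $a_1,\ldots,a_n\in\F$ and let $L_i(z)=\prod_{i'\ne i}(z-a_{i'})/(a_i-a_{i'})$. The generator of Shpilka and Volkovich \cite{sv} is the tuple
\[
G_\ell=\Bigl(\,\sum_{j=1}^{\ell}y_jL_i(z_j)\Bigr)_{i\in[n]}
\]
of polynomials in the seed variables $y_1,z_1,\ldots,y_\ell,z_\ell$. Finally, set
\[
\ell(k,w)=(4kw)^{2k^2+2k+3}.
\]

\subsection{Injectivity of the Generator}
\begin{theorem}\label{thm:main}
Let $A$ be the product of the layers of a read-$k$ program of width $w$, and let $\ell\ge\ell(k,w)$. Then $f(G_\ell)\ne0$ for every nonzero $f\in\F[A]$.
\end{theorem}
The number of seeds is independent of $n$, of the degrees, and of $\sigma$. The polynomial \eqref{eqn:model} is a linear combination of the entries of $A$, so the theorem applies to it. Nonlinear expressions in the entries are needed for the induction.

\begin{corollary}\label{cor:hitting}
Let $d\ge1$, let $\ell=\ell(k,w)$, and let $U\subseteq\F$ have $kn^2d+1$ elements. The set $G_\ell(U^{2\ell})$ has at most $(kn^2d+1)^{2\ell}$ points. It is a hitting set for all $n$-variate read-$k$ programs of width $w$ whose layers have degree at most $d$.
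\end{corollary}

\section{Extensions of the Main Theorem}\label{sec:ext}
Two larger classes reduce directly to Theorem~\ref{thm:main}; the reductions appear in Section~\ref{sec:proof-ext}. The first permits any algebraic combination of programs with unrelated orders.

\begin{corollary}\label{cor:compose}
Let $f_1,\ldots,f_c$ be computed by read-$k$ programs of width $w$, and let $\ell\ge\ell(ck,cw)$. For every polynomial $P$ over $\F$,
\[
P(f_1,\ldots,f_c)=0\quad\Longleftrightarrow\quad P\bigl(f_1(G_\ell),\ldots,f_c(G_\ell)\bigr)=0.
\]
\end{corollary}
The second permits a layer to involve any number of variables. It includes the usual branching programs with affine edge labels.
\begin{corollary}\label{cor:affine}
Let $f=u^\top B_1\cdots B_Nv\ne0$, where each $B_\nu$ is a $w\times w$ matrix whose entries are sums of univariate polynomials. If each variable occurs in at most $k$ of the matrices, then $f(G_\ell)\ne0$ for $\ell\ge\ell(k,2w)$.
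\end{corollary}

\section{Related Work}
The closest results concern oblivious programs and bounded-read formulas. The last subsection records a parallel argument and the sources of the remaining ideas.

\subsection{Oblivious Branching Programs}
Read-once programs have a polynomial-time white-box test \cite{rs}. Hitting sets of size $(ndw)^{O(\log n)}$ were constructed for a known order in \cite{fs13} and, following \cite{fss}, for an unknown order in \cite{agks}. The latter paper also obtains polynomial size for width two, and for constant width when all layers are invertible. Guo and Gurjar \cite{gg} save a factor $\log\log n$ in the exponent at small width. The known-order construction of \cite{gks} has size $nd\,w^{\log n}$ in characteristic zero or large characteristic. Where it applies, it depends better on $w$ than Corollary~\ref{cor:hitting}, whose exponent for $k=1$ is $O(w^7)$.

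Van Melkebeek and Morgan \cite{mm} proved that $G_{O(w)}$ hits read-once programs under the additional hypothesis that the polynomial has a monomial of degree $O(w)$. A recent preprint \cite{singh} announces an order-oblivious test for read-once programs in characteristic zero or greater than $2w$; it has not been checked or used here. Beyond a single read and the general bound of \cite{afssv}, sums of constantly many read-once programs have a polynomial-time white-box test and quasipolynomial hitting sets \cite{gkst}. Sums of powers of such programs are treated in \cite{kst}.

\subsection{Bounded-Read Formulas and Algebraic Independence}
Shpilka and Volkovich \cite{sv} introduced the strategy of finding a shift after which a nonzero polynomial survives on a few coordinates. That strategy is followed here. Later developments include tests for multilinear bounded-read formulas \cite{amv} and polynomial-size hitting sets for read-once formulas \cite{mv}. Substitutions that preserve transcendence degree were introduced into identity testing in \cite{bms}. They were applied, through Jacobians, to bounded-read formulas of bounded depth in \cite{asss}. The present argument avoids Jacobians and hence any restriction on the characteristic.

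\subsection{Other Related Topics}
A point of resemblance with \cite{silhouette} is the repeated completion of a corner from a block of full rank. Its Laplace transforms are not needed, and its geometric progression of directions has an earlier polynomial counterpart in \cite{fs12}. Cutting a product into blocks of equal rank is in the spirit of factorization forests \cite{simon} and of the rank induction for matrix semigroups in \cite{hopw}. The dimension count in Proposition~\ref{prop:remove} generalizes the classical stabilization of products of irreducible subvarieties of an algebraic group \cite{borel}. Grouping variables by the segments that read them is familiar from branching program lower bounds \cite{am}.

Polynomial-size hitting sets were recently obtained in characteristic zero for polynomials with few partial derivatives, and for noncommutative programs evaluated at matrices; see \cite{deriv} and the references there. Neither result covers the present setting, in which queries are scalars and width one already allows $2^n$ independent derivatives.

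\section{Algorithm and Applications}
The test evaluates $f$ on $G_\ell(U^{2\ell})$ and reports zero exactly when all values vanish. Over $\mathbb Q$ one may take $a_i=i$ and $U=\{0,\ldots,kn^2d\}$, so that the query points have polynomial bit length. Over a finite field, an extension of logarithmic degree suffices. For fixed $k$ and $w$, the list is produced in time polynomial in $n$ and $d$.

Corollary~\ref{cor:compose}, applied to a difference, gives an identifiability statement. For fixed $k$ and $w$, the values on one explicit set of polynomial size determine the computed polynomial, even among programs with different orders. Corollary~\ref{cor:affine} covers determinants of matrices of affine forms with bandwidth $\beta$ in which each variable occurs in at most $k$ rows. A row-by-row expansion need only remember which of $2\beta$ nearby columns have been used, so one may take $w=4^\beta$.

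\section{Sharpness of the Main Theorem}\label{sec:sharp}
The two statements below, proved in Section~\ref{sec:proof-sharp}, limit possible improvements of Theorem~\ref{thm:main}. The first shows that both hypotheses are needed. It uses a determinantal identity of the kind studied in \cite{mm}.
\begin{proposition}\label{prop:both}
If $n\ge2\ell+2$, there is a nonzero $f$ with $f(G_\ell)=0$ that has both a read-once program of width $2^{\ell+1}$ and a program of width three.
\end{proposition}
The proof of Theorem~\ref{thm:main} uses little about $G_\ell$. Over an algebraically closed field, call a sequence $X_0,X_1,\ldots$ of nonempty irreducible subvarieties of $\F^n$ a \emph{tower} if resetting any one coordinate of a point of $X_j$ to any value gives a point of $X_{j+1}$. In this generality, polynomial growth in $w$ cannot be avoided.
\begin{proposition}\label{prop:tower}
In the setting of Theorem~\ref{thm:main}, no nonzero element of $\F[A]$ vanishes on the term $X_{\ell(k,w)}$ of a tower. For every $h$, there are a tower in $\F^{4^h}$ and a nonzero polynomial that vanishes on $X_h$ and has a read-once program of width $2h+1$.
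\end{proposition}

\section{Directions for Future Research}
The main remaining question is whether read-$k$ programs of polynomial width have quasipolynomial hitting sets. For the generator $G_\ell$, Proposition~\ref{prop:both} leaves room for $\ell=O_k(\log w)$, although Proposition~\ref{prop:tower} shows that a proof would need more than the tower property. A second question is whether the size can be reduced to $C(k,w)\,(nd)^{O(1)}$ with an absolute exponent.

\section{Proof of Injectivity of the Generator}\label{sec:proof}
This section proves Theorem~\ref{thm:main} and Corollary~\ref{cor:hitting}, beginning with the required facts about transcendence degree.

\subsection{Transcendence Degree Preliminaries}
The first fact is standard: the quotient of a finitely generated domain over a field by a nonzero prime ideal has smaller dimension.
\begin{lemma}\label{lem:dim}
Let $\theta:R\to R'$ be a surjective homomorphism of finitely generated domains over a field. If the transcendence degree of $R'$ is at least that of $R$, then $\theta$ is injective.
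\end{lemma}
The second rests on the following form of Perron's theorem \cite{bms}. Over any field, algebraically dependent polynomials $g_1,\ldots,g_\delta$ of degree at most $D$, where $D\ge1$, satisfy a nonzero relation of degree at most $D^\delta$.
\begin{lemma}\label{lem:witness}
Let $g_1,\ldots,g_\delta$ be polynomials with coefficients in a domain $R$. There is a finite subset $W$ of the subring generated by their coefficients with the following property. For every homomorphism $\theta$ from $R$ to a field $\Omega$, the polynomials $\theta g_1,\ldots,\theta g_\delta$ are algebraically independent over $\Omega$ if and only if $\theta(\omega)\ne0$ for some $\omega\in W$.
\end{lemma}
\begin{proof}
Let $D\ge1$ bound the degrees. Form the matrix whose rows are the coefficient vectors of the products $g_1^{c_1}\cdots g_\delta^{c_\delta}$ with $\sum_i c_i\le D^\delta$. By Perron's theorem, the $\theta g_i$ are independent exactly when the image of this matrix has independent rows. Let $W$ consist of the minors that use all rows.
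\end{proof}
In particular, the transcendence degree of a tuple of polynomials cannot increase when its coefficients are specialized, and it does not change when the coefficient field is enlarged.

\subsection{Generic Points and Rank Completion}
Let $K\supseteq\F$ be a field and let $\alpha\in K^n$. For $T\subseteq[n]$ and $f\in\F[x]$, let $f^T\in K[x_T]$ be the result of substituting $x_i=\alpha_i$ for all $i\notin T$. Matrices are treated entrywise. The next observation, from \cite{sv}, is the only property of the generator that is used.
\begin{lemma}\label{lem:plant}
Take $\alpha=G_\lambda$, with $K$ the field of rational functions in its seeds. If $f^T\ne0$ and $|T|\le m$, then $f(G_{\lambda+m})\ne0$.
\end{lemma}
\begin{proof}
Write $T=\{i_1,\ldots,i_c\}$. Set $z_{\lambda+j}=a_{i_j}$ for $j\le c$, and set $y_{\lambda+j}=0$ for $j>c$. Then $f(G_{\lambda+m})$ becomes $f^T(\alpha_{i_1}+y_{\lambda+1},\ldots,\alpha_{i_c}+y_{\lambda+c})\ne0$.
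\end{proof}
The completion step \eqref{eqn:corner} takes the following form.
\begin{lemma}\label{lem:corner}
Let $Y,Z$ be square matrices over a field with $\rank YZ=\rank Y$. There is a matrix $C$ over the subfield generated by their entries such that $XY=XYZC$ for every $X$. In particular, $\rank XYZ=\rank XY$.
\end{lemma}
\begin{proof}
The column space of $YZ$ lies in that of $Y$ and has the same dimension. Hence $Y=YZC$ has a solution over that subfield. Multiply on the left by $X$.
\end{proof}

Now fix a read-$k$ program of width $w$. For a nonempty interval $I\subseteq[N]$, let $A_I$ be the ordered product of its layers, and let $\rho(I)$ be the rank of $A_I$ over $\F(x)$. Thus $J\subseteq I$ implies $\rho(J)\ge\rho(I)$. A \emph{family} is a set $\sI$ of pairwise disjoint intervals, and $\F[A_\sI]$ is the algebra generated by the entries of the $A_I$ with $I\in\sI$.

For $0\le r\le w$, an interval $I$ is \emph{$r$-simple} if it is a single layer or if $\rho(I)>r$. This property passes to subintervals. Put
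\[
s=4k^2w^2.
\]
The point $\alpha$ is \emph{$r$-generic} if $f(\alpha)\ne0$ whenever $0\ne f\in\F[A_\sI]$ and $\sI$ is a family of at most $s$ intervals, all $r$-simple. Such a point also controls the rank of intervals one level further down.

\begin{lemma}\label{lem:rank}
If $\alpha$ is $r$-generic and $\rho(I)=r$, then $\rank A_I^T=r$ for every $T\subseteq[n]$.
\end{lemma}
\begin{proof}
Since $\rank A_I(\alpha)\le\rank A_I^T\le\rho(I)$, it suffices to treat $A_I(\alpha)$. Cut $I$ from left to right into blocks $I_1,\ldots,I_c$, closing a block as soon as its value of $\rho$ reaches $r$ or $I$ ends. Each block is a union of at most two $r$-simple intervals, namely its last layer and the rest. If $J$ is one block or the union of two adjacent blocks, the minors of $A_J$ therefore lie in $\F[A_\sI]$ for a family of at most $4\le s$ such intervals. Thus $\rank A_J(\alpha)=\rho(J)$.

This proves the claim when $c=1$. Otherwise, for every $j<c$,
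\[
\rank A_{I_j}(\alpha)=\rank A_{I_j\cup I_{j+1}}(\alpha)=r.
\]
By Lemma~\ref{lem:corner}, the product of the first $j+1$ blocks has the same rank at $\alpha$ as the product of the first $j$. Induction on $j$ finishes the proof.
\end{proof}

\subsection{Removable Variables}
Throughout this subsection, fix $1\le r\le w$, an $r$-generic point $\alpha\in K^n$, and a set $T\subseteq[n]$. For a family $\sI$ and a set $S\subseteq T$, define
\[
\sA(\sI,S)=K\bigl[\,x_{T\setminus S},\ \text{entries of }A_I^T\text{ for }I\in\sI\,\bigr]\subseteq K[x_T].
\]
An index $i\in S$ is \emph{removable} from $\sA(\sI,S)$ if the substitution $x_i\mapsto\alpha_i$ is injective on this algebra. Injectivity passes to subalgebras. Variables are identified with their indices below.

\begin{lemma}\label{lem:simple}
Let $\sJ$ be a family of at most $k$ intervals, all $r$-simple, and let $S\subseteq T$ satisfy $|S|>kw^2$. Then some $i\in S$ is removable from $\sA(\sJ,S)$.
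\end{lemma}
\begin{proof}
Among the entries of the $A_J$, $J\in\sJ$, choose a maximal list $g_1,\ldots,g_\delta$ that is algebraically independent over $\F(x_{[n]\setminus S})$. Then $\delta\le kw^2$. Specialization cannot increase transcendence degree, so $\sA(\sJ,S)$ has transcendence degree at most $|T\setminus S|+\delta$ over $K$.

Complete the list to a transcendence basis of $\F(x)$ over $\F(x_{[n]\setminus S})$ using variables from $S$. Let $S'$ consist of the $\delta$ variables of $S$ that are not used. The $g_j$ are then independent over $\F(x_{[n]\setminus S'})$. Regard them as polynomials in $x_{S'}$, and let $\omega\in\F[x_{[n]\setminus S'}]$ be a nonzero member of the set $W$ from Lemma~\ref{lem:witness}.

Delete from $\sJ$ the layers that read $S'$. What remains is a family $\sJ'$ of at most $k+k\delta\le s$ intervals, all $r$-simple. The coefficients of the $g_j$ lie in $\F[A_{\sJ'}]$, and hence so does $\omega$. Therefore $\omega(\alpha)\ne0$.

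Choose $i\in S\setminus S'$. Since $\omega^{T\setminus\{i\}}\ne0$, the polynomials $g_j^{T\setminus\{i\}}$ are independent over $K(x_{T\setminus(S'\cup\{i\})})$, and thus over $K(x_{T\setminus S})$. The image of $\sA(\sJ,S)$ under $x_i\mapsto\alpha_i$ consequently has transcendence degree at least $|T\setminus S|+\delta$. Lemma~\ref{lem:dim} applies.
\end{proof}

The next proposition extends this conclusion to intervals of rank $r$. Define
\[
q=w^2+1,\qquad p=2qs,\qquad b=4pk^2,\qquad m_0=kw^2+1,\qquad m_t=2b^tm_{t-1}\quad(t\ge1).
\]
\begin{proposition}\label{prop:remove}
Let $\sI$ be a family of at most $s$ intervals, all $(r-1)$-simple, and let $0\le t\le k$. Suppose that $S\subseteq T$ has at least $m_t$ elements, each read at most $t$ times in $\bigcup\sI$. Then some $i\in S$ is removable from $\sA(\sI,S)$.
\end{proposition}
\begin{proof}
A variable of $S$ that is not read in $\bigcup\sI$ does not occur in the algebra and is removable. This settles $t=0$. For the induction step, assume that $t\ge1$ and that every variable of $S$ is read. Shrinking $S$ enlarges the algebra, so assume also that $|S|=m_t$.

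\smallskip\noindent\textbf{Step 1: separated groups of variables.}
Let $h=m_t/(2pk)$, a positive integer. Cut the intervals of $\sI$ into subintervals, called \emph{segments}, each containing at most $h$ layers that read $S$. This can be done with at most
\[
s+km_t/h=s+2pk^2\le b
\]
segments. The \emph{type} of a variable of $S$ is the set of segments that read it. There are at most $b^t$ types. A \emph{group} consists of all variables of one type, and it is \emph{large} if it has at least $m_{t-1}$ members. Fewer than $b^tm_{t-1}=m_t/2$ variables of $S$ lie outside large groups.

There are $p$ large groups with pairwise disjoint types. Indeed, after fewer than $p$ have been chosen, their segments read fewer than $pkh=m_t/2$ variables of $S$. Some variable in a large group is therefore read by none of those segments, and its group can be chosen next.

\smallskip\noindent\textbf{Step 2: a stretch of constant rank.}
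If a chosen group $S'$ has type $\sJ$, then $\sA(\sI,S)\subseteq\sA(\sJ,S')$, because no segment outside $\sJ$ reads $S'$. If all segments of $\sJ$ are $r$-simple, Lemma~\ref{lem:simple} finishes the proof. Assume therefore that each chosen type contains a segment that is not $r$-simple, and select one such segment from each type.

Since $p=2qs$, some $I\in\sI$ contains $2q$ selected segments. Name them, from left to right,
\[
E_1,\ J_1,\ E_2,\ J_2,\ \ldots,\ E_q,\ J_q.
\]
Each has more than one layer and rank at most $r$. Thus $I$ is not a single layer, and $\rho(I)\ge r$. It follows that
\begin{equation}\label{eqn:flat}
\rho(H)=r\qquad\text{for every $j$ and every interval $H$ with }E_j\subseteq H\subseteq I.
\end{equation}
Let $S_j$ be the group that contributed $J_j$, and let $\sJ_j$ be its type with $J_j$ deleted. This is a family of fewer than $k\le s$ intervals, all $(r-1)$-simple, in which each variable of $S_j$ is read at most $t-1$ times. By induction, some $i_j\in S_j$ is removable from $\sA(\sJ_j,S_j)$.

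Let $\Lambda$ be the field generated over $K$ by the variables in $T\setminus(S_1\cup\cdots\cup S_q)$. Write $\bx_j=x_{S_j}$, and let $\phi_j$ be the tuple of entries of the matrices $A_J^T$ with $J\in\sJ_j$. Because the chosen types are disjoint, $\phi_j$ and $A_{J_j}^T$ have entries in $\Lambda[\bx_j]$. Every segment $J$ outside the types of $S_1,\ldots,S_q$, including every $E_j$, has $A_J^T$ over $\Lambda$.

\smallskip\noindent\textbf{Step 3: choice of the variable.}
For tuples $\xi,\eta$, write $\td(\xi\mid\eta)$ for the transcendence degree of $\Lambda(\xi,\eta)$ over $\Lambda(\eta)$, and $\td(\xi)$ when $\eta$ is empty. For $j\le q$, let $Q_j=A_H^T$, where $H$ is the initial part of $I$ that ends with $E_j$. Put $Q_{q+1}=A_I^T$. The $w^2+2$ numbers
\[
e_j=\td(Q_j\mid\phi_1,\ldots,\phi_{j-1},\bx_j,\ldots,\bx_q),\qquad 1\le j\le q+1,
\]
lie in $\{0,\ldots,w^2\}$. Fix $j\le q$ with $e_{j+1}\le e_j$. Let $\theta$ be the substitution $x_{i_j}\mapsto\alpha_{i_j}$ on $\Lambda[\bx_1,\ldots,\bx_q]$, and put
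\[
\psi=(\phi_1,\ldots,\phi_{j-1},\bx_{j+1},\ldots,\bx_q).
\]
Then $\theta$ fixes $\psi$, while $e_j=\td(Q_j\mid\psi,\bx_j)$ and $e_{j+1}=\td(Q_{j+1}\mid\psi,\phi_j)$.

The algebra $R=\Lambda[\phi_j][\bx_g:g\ne j]$ is a localization of $\sA(\sJ_j,S_j)$ at polynomials fixed by $\theta$, so $\theta$ is injective on $R$. It contains $\psi$. It also contains the entries of $Q_j$, since $J_j$ lies to the right of $E_j$. Consequently,
\begin{equation}\label{eqn:chain}
e_j=\td(Q_j\mid\psi,\phi_j)=\td(\theta Q_j\mid\psi,\theta\phi_j)=\td(\theta Q_j\mid\psi,\theta\bx_j).
\end{equation}
For the first equality, regard $\psi$ and $(\psi,Q_j)$ as tuples of polynomials in the variables $\bx_g$, $g\ne j$. Enlarging the coefficient field from $\Lambda(\phi_j)$ to $\Lambda(\bx_j)$ changes neither transcendence degree, and so does not change their difference. The second equality holds because $\theta$ is injective on $R$. The third is proved like the first, with $\Lambda(\theta\phi_j)\subseteq\Lambda(\theta\bx_j)$.

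\smallskip\noindent\textbf{Step 4: completion of the corner.}
Write $Q_{j+1}=Q_jM$, where $M$ is the product of the intervening segments. These include $J_j$ and no other $J_g$, so $M$ has entries in $\Lambda[\psi,\bx_j]$. Take $Y=A_{E_j}^T$ and $Z=\theta M$. Both $Y$ and $YZ$ have the form $A_H^{T\setminus\{i_j\}}$ with $E_j\subseteq H\subseteq I$. By \eqref{eqn:flat} and Lemma~\ref{lem:rank}, both have rank $r$.

The matrix $\theta Q_j$ has the form $XY$, and $\theta Q_{j+1}=XYZ$. Lemma~\ref{lem:corner} gives $\theta Q_j=(\theta Q_{j+1})C$ with $C$ over $\Lambda(\psi,\theta\bx_j)$. Together with \eqref{eqn:chain}, this yields
\[
e_{j+1}\le e_j\le\td(\theta Q_{j+1}\mid\psi,\theta\bx_j)\le\td(\theta Q_{j+1}\mid\psi,\theta\phi_j).
\]
Injectivity on $R$ also gives $\td(\psi,\phi_j)=\td(\psi,\theta\phi_j)$. Adding these relations,
\[
\td(\psi,\phi_j,Q_{j+1})\le\td(\psi,\theta\phi_j,\theta Q_{j+1}).
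\]
By Lemma~\ref{lem:dim}, $\theta$ is injective on $\Lambda[\psi,\phi_j,Q_{j+1}]$.

This algebra contains $\sA(\sI,S)$. The variables $x_{T\setminus S}$ lie in $\Lambda$. Every segment other than $J_1,\ldots,J_j$ has its matrix over $\Lambda[\psi,\phi_j]$. Finally, $J_1,\ldots,J_j$ occur only within the initial factor $Q_{j+1}$ of $A_I^T$. Thus $i_j$ is removable from $\sA(\sI,S)$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:hitting}}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
It will be shown by downward induction on $r$ that $G_{s+(w-r)m_k}$ is $r$-generic for $0\le r\le w$.

\smallskip\noindent\textbf{Base case.}
Every $w$-simple interval is a single layer. Each polynomial in the definition of a $w$-generic point therefore involves at most $s$ variables. Apply Lemma~\ref{lem:plant} with $\lambda=0$ and with $T$ the set of those variables.

\smallskip\noindent\textbf{Induction step.}
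Suppose that $r\ge1$ and that $\alpha=G_\lambda$ is $r$-generic. Let $\sI$ be a family of at most $s$ intervals, all $(r-1)$-simple, and let $0\ne f\in\F[A_\sI]$. Since $f^{[n]}=f$, there is a minimal set $T$ with $f^T\ne0$. Note that $f^T\in\sA(\sI,T)$. If $|T|\ge m_k$, Proposition~\ref{prop:remove} with $S=T$ and $t=k$ provides $i\in T$ with $f^{T\setminus\{i\}}\ne0$, contrary to minimality. Hence $|T|<m_k$, and Lemma~\ref{lem:plant} gives $f(G_{\lambda+m_k})\ne0$. Thus $G_{\lambda+m_k}$ is $(r-1)$-generic.

\smallskip
If $A=0$, then $\F[A]=\F$ and there is nothing to prove. Otherwise $[N]$ is $0$-simple, so no nonzero element of $\F[A]$ vanishes at $G_{s+wm_k}$. The same holds for every larger index, as is seen by setting the extra $y_j$ to zero. Finally, $2b\le128k^4w^4\le(4kw)^4$, and so
\[
s+wm_k\le4k^2w^2+2kw^3(2b)^{k(k+1)/2}\le(4kw)^{2k^2+2k+3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hitting}]
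A nonzero $f$ in the class has total degree at most $knd$. By Theorem~\ref{thm:main}, $f(G_\ell)$ is nonzero, and its degree in each seed variable is at most $kn^2d<|U|$. It therefore cannot vanish on all of $U^{2\ell}$.
\end{proof}

\section{Proofs of the Extensions}\label{sec:proof-ext}
In this section and the next, rectangular matrices are padded with zeros and constant matrices are absorbed into adjacent layers.
\begin{proof}[Proof of Corollary~\ref{cor:compose}]
Run the $c$ programs one after another on $c$ diagonal blocks, with identity matrices on the idle blocks. The result is a read-$ck$ program of width $cw$ whose algebra $\F[A]$ contains $P(f_1,\ldots,f_c)$. Apply Theorem~\ref{thm:main}.
\end{proof}
\begin{proof}[Proof of Corollary~\ref{cor:affine}]
Write $B_\nu=C_0+\sum_iC_i(x_i)$, where $C_0$ is constant and the sum runs over the variables that occur in $B_\nu$. Then
\[
B_\nu=\begin{bmatrix}\mathrm{Id}&C_0\end{bmatrix}
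\Biggl(\prod_i\begin{bmatrix}\mathrm{Id}&C_i(x_i)\\0&\mathrm{Id}\end{bmatrix}\Biggr)
\begin{bmatrix}0\\\mathrm{Id}\end{bmatrix}.
\]
Hence $f$ has a read-$k$ program of width $2w$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Proofs of the Sharpness Results}\label{sec:proof-sharp}
Programs of width $w$ can be multiplied in width $w$ by concatenation. Any number of them can be added in width $w+2$, by running them in turn while two extra coordinates hold the constant $1$ and the running sum.

\begin{proof}[Proof of Proposition~\ref{prop:both}]
Put $\Pi(z)=\prod_i(z-a_i)$ and $c_i=\prod_{i'\ne i}(a_i-a_{i'})$, and define
\[
f=\det\left[\frac{c_ix_i-c_{i'}x_{i'}}{a_i-a_{i'}}\right]_{1\le i\le\ell+1<i'\le2\ell+2}.
\]
Setting $x_i=1/c_i$ and $x_{i'}=0$ gives a Cauchy determinant, so $f\ne0$. At $x=G_\ell$, the $(i,i')$ entry equals
\[
\sum_{j=1}^{\ell}\frac{y_j\Pi(z_j)}{(z_j-a_i)(z_j-a_{i'})}.
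\]
The matrix then has rank at most $\ell$, and $f(G_\ell)=0$.

Each variable occurs in one row or one column, so $f$ is multilinear. It is thus a bilinear form in the $2^{\ell+1}$ multilinear monomials in the row variables and those in the column variables. Building these monomial vectors one variable at a time gives a read-once program of width $2^{\ell+1}$. Adding the monomials of $f$ one at a time gives a program of width three.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tower}]
Replace $G_\lambda$ by the generic point of $X_\lambda$, with coordinates in the function field of $X_\lambda$. If $f^T\ne0$ and $|T|\le m$, then $f$ is nonzero at a point obtained from a point of $X_\lambda$ by resetting at most $m$ coordinates. This point lies in $X_{\lambda+m}$. Thus Lemma~\ref{lem:plant} remains valid. Since the terms of a tower are nested, the proof of Theorem~\ref{thm:main} gives the first claim.

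For the second, let $f_0$ be a variable and let $f_{j+1}=f_j^{(1)}f_j^{(2)}+f_j^{(3)}f_j^{(4)}$, using four copies of $f_j$ on disjoint variables. Then $f_h$ has a read-once program of width $2h+1$.

Each $f_j$ is irreducible. For $j\ge1$, two nonconstant factors of this multilinear polynomial would have disjoint variables. One could then choose a variable from each factor so that the two lie in different summands. The corresponding mixed derivative would be nonzero by the factorization and zero by the decomposition as a sum.

For $j\le h$, let $X_j$ be the common zero set of the $4^{h-j}$ copies of $f_j$ in $f_h$, and let $X_j$ be the whole space for $j>h$. Each $X_j$ is a product of irreducible varieties and is therefore irreducible. For $j<h$, resetting one coordinate of a point of $X_j$ makes at most one copy of $f_j$ nonzero, so all copies of $f_{j+1}$ still vanish. The $X_j$ thus form a tower, and $f_h$ vanishes on $X_h$.
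\end{proof}

\end{document}
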